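\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\E}{\mathbb E}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\T}{\mathcal T}
\title{The Congestion--Throughput Tradeoff\\ for Integral Routing in Undirected Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized polynomial-time $(\log n)^{O(1/c)}$-approximation
for maximum edge-disjoint paths with congestion $c$ in undirected graphs,
for all $2\leq c\leq\log\log n/\log\log\log n$. Up to the constant in the
exponent, this matches the hardness bound of Andrews, Chuzhoy,
Guruswami, Khanna, Talwar, and Zhang. With congestion
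$(\log\log n)^{O(1)}$, the algorithm routes a $1-o(1)$ fraction of the
fractional optimum. Even a constant fraction previously required the
congestion $O(\log n/\log\log n)$ of Raghavan and Thompson's 1987
rounding. In graphs of sufficiently large polylogarithmic edge
connectivity we route all pairs, with congestion within
$O(\log\log n/\log\log\log n)$ of optimal.

The algorithm rounds the flow independently, deletes overloaded portions
of paths, and repairs the gaps along a tree decomposition of the
capacities. A random shortcutting rule makes the gaps sparse in every cut
of the tree. The polylogarithmic loss of the tree then falls only on a
negligible part of the traffic.
\end{abstract}

\section{Introduction}

Trees describe fractional routing in undirected networks up to a
logarithmic factor. R\"acke~\cite{R02,R08} proved this for decomposition
trees, and Hajiaghayi~\cite{H26} recently obtained the optimal bound with
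spanning trees. These schemes split each demand among many paths.
Splitting matters: on a family constructed in~\cite{H26}, a mixture of
spanning trees has congestion close to one although every single tree
has quadratic congestion. We study what is lost when each demand must
follow one path.

In \emph{edge-disjoint paths with congestion}, the input is a graph and a
list of vertex pairs. The goal is to connect as many pairs as possible
while using each edge at most $c$ times. The benchmark is the optimum
with congestion one. Raghavan and Thompson~\cite{RT} obtained a constant
approximation with $c=O(\log n/\log\log n)$. Andrews~\cite{And} obtained
a polylogarithmic approximation with $c=(\log\log n)^{O(1)}$.
Chuzhoy~\cite{Chu} lowered the congestion to $14$, and Chuzhoy and
Li~\cite{CL} lowered it to two.

The known lower bound has a different shape. Andrews et
al.~\cite{ACGKTZ} showed that for every $\varepsilon>0$ there is
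$\gamma>0$ for which the problem is hard to approximate within
\begin{equation}\label{eq:hard}
 (\log n)^{(1-\varepsilon)/(c+2)}
 \qquad\text{for }1\leq c\leq\gamma\log\log n/\log\log\log n,
\end{equation}
unless $\mathrm{NP}\subseteq\mathrm{ZPTIME}(n^{\mathrm{polylog}\,n})$.
This exponent tends to zero as $c$ grows, while those of the algorithms
do not. For a constant approximation, the congestion known to be
necessary and the congestion known to suffice were exponentially far
apart.

We show that the lower bound has the right shape.

\subsection{Results}

Let $G=(V,E)$ be an undirected multigraph with unit capacities and $k$
demand pairs, and put $n=|V|+|E|+k$. Let $\LP$ be the maximum value of a
fractional multicommodity flow that sends at most one unit for each pair
and at most one unit through each edge.

\begin{theorem}[Congestion and throughput]\label{thm:main}
There are an absolute constant $A$ and a randomized polynomial-time
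algorithm that, given an integer $c\geq2$, routes with congestion at most
$c$ and with high probability at least the following number of pairs:
\begin{enumerate}[label=(\roman*)]
\item $\LP/(\log n)^{A/c}$, if $c\leq\log\log n/\log\log\log n$;
\item $(1-O(1/\log n))\,\LP$, if $c\geq(\log\log n)^A$.
\end{enumerate}
\end{theorem}

\paragraph{Tightness.}
For $c\geq2$ in the range of~\eqref{eq:hard}, and under its complexity
assumption, the best approximation ratio is therefore
$(\log n)^{\Theta(1/c)}$. For example, a
$(\log n)^\varepsilon$-approximation needs congestion
$\Theta(1/\varepsilon)$. The congestion needed for a constant
approximation is $(\log\log n)^{\Theta(1)}$.

\paragraph{Routing every pair.}
Our algorithm discards pairs only because of small cuts. If there are
none, it also improves on randomized rounding for congestion
minimization.

\begin{theorem}[Highly connected graphs]\label{thm:all}
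There is an absolute constant $A$ with the following property. If $G$ is
$(\log n)^A$-edge-connected and all pairs can be routed fractionally with
congestion $\lambda\geq1$, then a randomized polynomial-time algorithm
routes all pairs integrally, with high probability, with congestion
$O(\lambda\log\log n/\log\log\log n)$.
\end{theorem}

We do not prove such a bound for all pairs in arbitrary graphs, and
Theorem~\ref{thm:main} counts pairs without weights. Our exponents are
large and have not been optimized.

\subsection{Related work}

\paragraph{Disjoint paths.}
Rounding the flow relaxation gives ratio $n^{O(1/c)}$, also in directed
graphs~\cite{BS}. There polynomial ratios are necessary for constant
$c$~\cite{CGKT}, so our results depend on undirectedness. Planar graphs
admit a constant approximation with congestion two~\cite{SS}. The
polylogarithmic algorithms of~\cite{Chu,CL} start with the well-linked
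decomposition of Chekuri, Khanna, and Shepherd~\cite{CKS}, which already
gives up a polylogarithmic factor of the flow. If all flow paths have
polylogarithmic length, the local lemma gives congestion
$O(\log\log n/\log\log\log n)$~\cite{LLRS}. Our difficulty is that flow
paths can have polynomial length.

\paragraph{Routing with spare capacity.}
Rao and Zhou~\cite{RZ} obtain a polylogarithmic approximation in highly
connected graphs. They split the graph into random edge-disjoint
subgraphs and play one round of the cut-matching game~\cite{KRV} in each.
Our repair network applies their device at every cluster of a R\"acke
hierarchy. Contracting small well-linked clusters, and restarting when a
better contraction is found, follows Andrews~\cite{And} and
Chuzhoy~\cite{Chu}. Chalermsook, Chuzhoy, Ene, and Li~\cite{CCEL} use
related ideas to route a polylogarithmic fraction of every large demand.
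These works send all routed traffic through such structures. We use them
only to repair an independently rounded flow.

\paragraph{Routing on trees.}
If all edges of a graph must be routed on one spanning tree, the best
known approximation ratios are polynomial; see~\cite{ACKT,HH} for recent
progress. We use the hierarchy of Bienkowski, Korzeniowski, and
R\"acke~\cite{BKR} in place of the sharper distributions
of~\cite{R08,H26}, because its flows stay inside their clusters. Any
polylogarithmic quality is enough for us.

\paragraph{Organization.}
Section~\ref{sec:approach} outlines the argument, and
Section~\ref{sec:prelim} states the tools. Sections~\ref{sec:repair}
and~\ref{sec:thin} treat highly connected graphs and prove
Theorem~\ref{thm:all}. Sections~\ref{sec:structure} and~\ref{sec:route}
extend the method to all graphs. Section~\ref{sec:final} deduces
Theorem~\ref{thm:main}.

\section{Our approach and techniques}\label{sec:approach}

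Scale a feasible flow by $\alpha$ and sample paths independently. A fixed
edge receives $t$ paths with probability at most $(e\alpha/t)^t$.
Classical rounding makes this probability polynomially small. We only
make it polylogarithmically small, which permits
$\alpha=(\log n)^{-O(1/t)}$. A long path will then meet many overloaded
edges. We delete those portions and reconnect the ends of each gap.

\paragraph{Repairing along a tree.}
In a highly connected graph, a hierarchy of cuts certifies that the gaps
can be closed. If the number of gaps across each of its cuts is a small
polylogarithmic fraction of the capacity, then all gaps can be closed by
edge-disjoint paths.

\paragraph{Making the gaps concentrate.}
This condition holds in expectation, but it can fail with substantial
probability. A few paths that wind back and forth across a large cut can
overload all of it. We therefore shortcut any sampled path that meets too
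much of the flow across one cut. The shortcut joins a random early
meeting to a random late meeting. There are many choices for its ends, so
shortcuts are themselves sparse in every cut. Afterwards each path has
bounded influence on each cut, and a moment estimate gives concentration.

\paragraph{Creating high connectivity.}
In a general graph we first compress terminal-free sets with small
boundary. We then find disjoint expanders, called hubs, to which every
node has a short path. Contracting around the hubs leaves highly
connected regions joined by $k\cdot\mathrm{polylog}\,n$ edges. An average
flow path uses only polylogarithmically many of these edges. We can
afford to discard it if it is overloaded near one of them.

\section{Preliminaries}\label{sec:prelim}

Put $\ell=\lceil\log_2n\rceil$. We assume that $n$ exceeds a large
constant; smaller instances are solved by enumeration. All auxiliary
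graphs have size $n^{O(1)}$. High probability means probability at least
$1-n^{-a}$ for any desired constant $a$. Fix
\begin{equation}\label{eq:par}
\begin{gathered}
 D=\ell^{13},\qquad B=\chi=\ell^{40},\qquad \Gamma=\ell^{54},\qquad
 m=\ell^{138},\\
 K=\ell^{200},\qquad P=4\ell K,\qquad \eta=\ell^{-250}.
\end{gathered}
\end{equation}
Write $e(U,U')$ for the number of edges between disjoint sets and
$\partial(U)$ for the number of edges leaving $U$. A set $S$ is
\emph{$\theta$-linked} for a vertex weighting $w$ if
\[
 e(U,S\setminus U)\geq\theta\min\{w(U),w(S\setminus U)\}
 \qquad(U\subseteq S).
\]
For $w\equiv1$ we call $S$ a \emph{$\theta$-expander}.

\begin{fact}[Leighton and Rao~\cite{LR}]\label{f:lr}
If $w$ has support of size $r$, a cut minimizing
$e(U,S\setminus U)/\min\{w(U),w(S\setminus U)\}$ within a factor
$O(\log r)$ can be found in polynomial time. In an $N$-vertex
$\theta$-expander of maximum degree $\Delta$, any demands totalling at
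most one at each vertex can be routed fractionally with edge load
$O(\theta^{-1}\log N)$ on paths of length $O(\Delta\theta^{-1}\log N)$.
\end{fact}

\begin{fact}[Cut-matching game~\cite{KRV}]\label{f:krv}
Given a set of even size $n^{O(1)}$, a randomized polynomial-time
strategy adaptively proposes $O(\ell^2)$ bisections. If each is answered
by a perfect matching across it, then the union of the matchings is a
$\frac12$-expander with high probability.
\end{fact}

\begin{fact}[Hierarchy~\cite{R02,BKR}]\label{f:tree}
For a connected multigraph one can construct in polynomial time a rooted
tree $\T$ of vertex sets, of height $h=O(\ell)$, as follows. The root is
the whole vertex set, the children of each set partition it, and the
leaves are singletons. Each internal set $S$ is
$\Omega(\ell^{-3})$-linked for $w_S$, where $w_S(v)$ counts the edges at
$v$ that leave the child containing $v$.
\end{fact}

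The last property is the cut condition for the product flow
that~\cite{BKR} routes inside $S$. We identify each nonroot set $S$ with
the tree edge above it and call it a \emph{tree cut}. The tree cuts
separating two vertices are exactly the edges of the tree path between
their leaves.

\begin{fact}[Chuzhoy's grouping theorem~\cite{Chu}]\label{f:chu}
Suppose a connected graph is $\theta$-linked for the indicator of a set
of $r\geq2$ degree-one terminals. The terminals can be partitioned into
parts of size $(\log 2r)^{O(1)}/\theta$ so that any set of terminal pairs
with at most one endpoint in each part can be routed integrally with
congestion $O(1)$. The partition and the routing are found in randomized
polynomial time.
\end{fact}

We use three probabilistic inequalities.
\begin{enumerate}[label=(P\arabic*)]
\item A $\kappa$-edge-connected $N$-vertex graph has $N^{O(a)}$ cuts of
size at most $a\kappa$~\cite{Kar}. Hence, if a cut of size $s$ fails with
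probability at most $\exp(-\ell^2s/\kappa)$, then with high probability
no cut fails.
\item A sum of $s$ variables in $[0,1]$ with a dependency graph of maximum
degree $d$ falls $y$ below its mean with probability at most
$\exp(-2y^2/((d+1)s))$~\cite{Jan}.
\item In a finite product space, the probability that two events occur
with disjoint certifying sets of coordinates is at most the product of
their probabilities~\cite{Rei}.
\end{enumerate}
The next two lemmas are standard.

\begin{lemma}[Disjoint choices]\label{lem:lll}
Each of several items has an explicit distribution over sets of size at
most $L$. If every element is covered at most $1/(8L)$ times in
expectation, then pairwise disjoint sets, one from each support, can be
found in randomized polynomial time.
\end{lemma}
\begin{proof}
Sample independently, with one bad event for each intersecting pair of
outcomes of distinct items. The events involving a fixed item have total
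probability at most $1/8$. Those sharing an item with a given event thus
have total probability at most $1/4$. The asymmetric local lemma holds
with weights equal to twice the probabilities, and~\cite{MT} gives the
algorithm.
\end{proof}

\begin{lemma}[Grouping]\label{lem:group}
Let a connected graph have degrees and vertex weights at most $\Delta$,
and total weight at least $z\geq\Delta$. Its vertices can be partitioned
into connected sets with weights in $[z,(\Delta+2)z]$.
\end{lemma}
\begin{proof}
In a rooted spanning tree, repeatedly remove a lowest subtree of weight
at least $z$. Its weight is at most $(\Delta+1)z$. Merge the final
remainder, of weight less than $z$, with an adjacent part.
\end{proof}

\section{Integral routing along a hierarchy}\label{sec:repair}

The next lemma allows some pairs of edges to be declared in conflict.
This will let us lift its paths out of a contracted graph.

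\begin{lemma}[Repair network]\label{lem:repair}
Let $R$ be a $K$-edge-connected multigraph with hierarchy $\T$, in which
each edge conflicts with at most $\chi$ others. Suppose each tree cut $S$
separates at most $\partial(S)/\Gamma$ members of a given multiset of
vertex pairs. With high probability, we can connect all these pairs in
polynomial time by edge-disjoint paths whose union contains no two
conflicting edges.
\end{lemma}

\begin{proof}
Put $\beta=\ell^4$, so that each internal set $S$ is $1/\beta$-linked for
$w_S$. Let $U$ be the side of smaller weight in a cut of $R[S]$ with $s$
edges. Then
\begin{equation}\label{eq:light}
 w_S(U)\leq\beta s,\qquad K\leq\partial_R(U)\leq s+w_S(U)\leq2\beta s.
\end{equation}
Thus $R[S]$ has edge connectivity at least $\ell^{196}/2$. By (P1), a
failure probability $\exp(-2s\ell^{-194})$ per cut suffices for a union
bound over all cuts of all the graphs $R[S]$.

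\emph{Colors.}
Put $q=\ell^4$ and $p=1/(2q\chi)$. Independently give each edge one of
$q$ tentative colors, each with probability $p$, or no color. An edge
keeps its color if no conflicting edge has a tentative color. It ends
with a given color with probability at least $p/2$. These indicators have
a dependency graph of degree at most $(\chi+1)^2$. By (P2), a cut of size
$s$ has fewer than $ps/4$ edges of a given color with probability
$\exp(-\Omega(s\ell^{-168}))$. With high probability, every color
therefore contains a $p/4$ fraction of every cut of every $R[S]$.

\emph{Portals.}
For each pair and each tree cut $S$ separating it, independently choose a
uniform edge leaving $S$. Its endpoint in $S$ is a \emph{portal}. List
the portals of a pair in the order of its tree path. The first and last
are the ends of the pair. Two consecutive portals belong to tree edges
meeting at an internal set $S$, and both lie in $S$. They form a
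\emph{task} in $S$. It suffices to connect all tasks.

The task endpoints in $S$ are portals of $S$ or of its children. Their
expected number in $U\subseteq S$ is at most $2w_S(U)/\Gamma$.
By~\eqref{eq:light} and a Chernoff bound, the lighter side of a cut of
size $s$ has more than $4\beta s/\Gamma$ of them with probability at most
$\exp(-2\beta s/(3\Gamma))$. With high probability this happens for no
cut.

\emph{Connecting the tasks.}
Place $M=\ell^5$ slots at each task endpoint in $S$. Every cut of $R[S]$
of size $s$ has a side with at most $4M\beta s/\Gamma\leq ps/4$ slots.
By integral max-flow, any bisection of the slots can be matched by
edge-disjoint paths of any prescribed color inside $S$. Play the game of
Fact~\ref{f:krv}, with a new color in each round. Sets at the same depth
of $\T$ are disjoint and can share colors. Hence $O(h\ell^2)\leq q$
colors suffice to make all matching paths edge-disjoint.

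For each $S$ we obtain a $\frac12$-expander of degree $O(\ell^2)$ on its
slots. Split each task evenly among $M$ disjoint pairs of its own slots.
Fact~\ref{f:lr} routes the tasks in this expander with edge load
$O(\ell/M)$ on paths of length $O(\ell^3)$. The product of these bounds
is $O(1/\ell)$, so Lemma~\ref{lem:lll} selects edge-disjoint paths.
Replace their edges by the matching paths. Only colored edges are used,
and no two of those conflict.
\end{proof}

\section{Thinning a random routing}\label{sec:thin}

\subsection{Blocks and shortcuts}

We describe the procedure abstractly, since it is used twice. Let $\T$ be
a disjoint union of hierarchies of height at most $h=O(\ell)$, in which
every tree cut has $\partial(S)\geq K$. Each demand independently chooses
at most one of its paths, taking $p$ with probability $x_p$. A path
carries an ordered list of disjoint \emph{blocks}, each a set of at most
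$2B$ elements of a ground set. Blocks of different paths are regarded as
distinct, and a block $b$ of $p$ has weight $x_b=x_p$. Two blocks
\emph{meet} if they share an element. Each block has a subtree
$\sigma(b)$ of $\T$ with at most $6Bh$ edges. Write
$\mathcal B_S=\{b:S\text{ is an edge of }\sigma(b)\}$. For an integer
$1\leq t\leq\ell$, assume:
\begin{enumerate}[label=(B\arabic*)]
\item The blocks containing any one element have total weight at most
$\mu$, where $(e\mu/t)^t\leq\eta$. In particular, $\mu\leq\ell$.
\item The total weight of $\mathcal B_S$ is at most $3\ell\,\partial(S)$
for every tree cut $S$.
\item Blocks that meet have intersecting subtrees.
\end{enumerate}

The \emph{influence} of a block $a$ on $S$ is the total weight of the
blocks in $\mathcal B_S$ that meet $a$. It is at most $2B\ell$. The
influence of a list of blocks is the sum of their influences.

\paragraph{Step 1: shortcuts.}
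Treat each chosen path independently, and consider the tree cuts $S$ in a
fixed order. If the remaining list has influence at most $3m$ on $S$, do
nothing. Otherwise take its shortest prefix and its shortest suffix of
influence at least $m$. Their influences sum to at most
$2m+4B\ell\leq3m$, so they are disjoint. Among pairs $(a,b)$ with $a$ in
the prefix and $b\in\mathcal B_S$ meeting $a$, choose one with
probability proportional to $x_b$. Choose $(a',b')$ from the suffix in
the same way. Delete the part of the path strictly between $a$ and $a'$,
and call these two blocks \emph{linked}. The demand \emph{charges} the
four blocks $a,b,b',a'$.

The subtrees of $b$ and $b'$ share the edge $S$. By (B3),
\begin{equation}\label{eq:link}
 \sigma(a)\cup\sigma(b)\cup\sigma(b')\cup\sigma(a')
 \quad\text{is connected.}
\end{equation}
Call the blocks left after Step~1 \emph{surviving}. The surviving blocks
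of each demand have influence at most $3m$ on every tree cut.

\paragraph{Step 2: overloads.}
Consider the demands in a fixed order. An element is \emph{full} once it
lies in surviving blocks of $t$ earlier demands. The current demand
deletes and charges each of its surviving blocks that contains a full
element. Its other surviving blocks are \emph{kept}. Each element lies in
at most $t$ kept blocks.

\subsection{Concentration of the charges}

The moment argument below is in the style of upper-tail bounds for
subgraph counts~\cite{JOR}. The shortcuts supply the bounded influence
that it needs.

\begin{lemma}[Sparse charges]\label{lem:charge}
With high probability, for every tree cut $S$, at most
$\partial(S)/\Gamma$ demands charge a block in $\mathcal B_S$.
\end{lemma}

\begin{proof}
Fix $S$, and note that $\partial(S)/\Gamma\geq\ell^{146}$.

\emph{Charges in Step 1.}
Let $a$ and $b$ meet. The path of $a$ is chosen with probability $x_a$.
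For each edge of $\sigma(b)$, the pair $(a,b)$ is then selected with
conditional probability at most $x_b/m$. It is thus selected at most
$6Bh\,x_ax_b/m$ times in expectation. The blocks meeting a given block
weigh at most $2B\ell$. Counting both positions in the pair, a block $b$
is charged at most $24B^2h\ell\,x_b/m$ times in expectation. By (B2), the
expected number of demands charging $\mathcal B_S$ is at most
\[
 72B^2h\ell^2\,\partial(S)/m=O\bigl(\partial(S)/(\ell\Gamma)\bigr).
\]
Demands act independently in this step. By a Chernoff bound, their number
is at most $\partial(S)/(2\Gamma)$ with high probability.

\emph{Charges in Step 2.}
Let $\mathcal E_b$ be the event that some element of $b$ lies in
surviving blocks of at least $t$ demands. By (B1),
$\Pr[\mathcal E_b]\leq2B\mu^t/t!\leq2B\eta$. Define
\[
 Z=\sum_{b\in\mathcal B_S}x_b\mathbf1_{\mathcal E_b},
 \qquad\text{so that}\qquad \E Z\leq6B\ell\eta\,\partial(S).
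\]
Work in the product space with one coordinate per demand, recording its
path and shortcuts. Fix blocks $b_1,\ldots,b_{r-1}$, and let $\mathcal E$
be the intersection of their events. Whenever $\mathcal E$ occurs, some
set of at most $tr$ demands certifies it. The blocks of $\mathcal B_S$
that meet surviving blocks of these demands weigh at most $3mtr$. For any
other block $b\in\mathcal B_S$, an occurrence of $\mathcal E_b$ is
certified by different demands. By (P3),
\[
 \E[\mathbf1_{\mathcal E}Z]\leq(3mtr+\E Z)\Pr[\mathcal E].
\]
Multiplying by $x_{b_1}\cdots x_{b_{r-1}}$ and summing gives
$\E Z^r\leq(3mtr+\E Z)\,\E Z^{r-1}$. Hence
$\E Z^r\leq(3mtr+\E Z)^r$. With $r=\ell^2$, Markov's inequality gives
\[
 Z\leq6m\ell^3+2\E Z
\]
except with probability $2^{-\ell^2}$.

Let $Y$ count the demands that charge $\mathcal B_S$ in Step~2. Let
$\pi_i$ be the probability that demand $i$ does so, conditional on the
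earlier demands. It is at most the weight of those blocks in
$\mathcal B_S$ that belong to paths of $i$ and already contain a full
element. Therefore $\sum_i\pi_i\leq Z$ in every outcome. Successive
conditioning gives $\E\exp(Y-(e-1)\sum_i\pi_i)\leq1$. Except with a
further probability $e^{-\ell^2}$,
\[
 Y\leq2Z+\ell^2\leq13\ell^{141}+24\ell^{-209}\partial(S)
 \leq\partial(S)/(2\Gamma).
\]
A union bound over the tree cuts finishes the proof.
\end{proof}

A \emph{jump} is a pair of vertices of a chosen path that we intend to
reconnect. Call it \emph{covered} if every tree cut separating it is an
edge of $\sigma(b)$ for a block $b$ charged by its demand.

\begin{lemma}[Merging jumps]\label{lem:merge}
Suppose each of a set of demands is connected by retained subpaths and
covered jumps, and the conclusion of Lemma~\ref{lem:charge} holds. By
discarding subpaths and merging jumps, we can keep these demands
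connected and ensure that each tree cut $S$ separates at most
$\partial(S)/\Gamma$ jumps.
\end{lemma}
\begin{proof}
Suppose one tree cut separates both a jump $(u,v)$ and a later jump
$(u',v')$ of the same demand. Replace them and everything between them by
$(u,v')$. The two old tree paths share an edge, so their union contains
the new tree path. The new jump is therefore covered. When no merge is
possible, $S$ separates at most one jump of each demand, and only if that
demand charges $\mathcal B_S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Take $A$ large enough that $G$ is $K$-edge-connected, and construct its
hierarchy. Choose $t_0=O(\log\ell/\log\log\ell)$ with
$(e/t_0)^{t_0}\leq\eta$, and put $t=\lceil\lambda t_0\rceil$. If
$t>\ell$, independent rounding already has congestion $O(t)$ with high
probability.

Otherwise let every demand choose a path from its unit flow. Take $E$ as
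the ground set, and make each edge of each path a block. Its subtree is
the tree path between its endpoints. Conditions (B1)--(B3) hold with
$\mu=\lambda$. After thinning, replace each maximal deleted subpath by a
jump between its ends. This subpath consists of edges charged in Step~2
and stretches between linked edges. By~\eqref{eq:link}, its ends lie in a
connected union of charged subtrees, so the jump is covered.
Lemmas~\ref{lem:merge} and~\ref{lem:repair}, with no conflicts, connect
the merged jumps by edge-disjoint paths. The total congestion is at most
$t+1$.
\end{proof}

\section{Hubs and highly connected regions}\label{sec:structure}

We now prepare an arbitrary graph for the same procedure. We may assume
$\LP\geq1$, since otherwise no pair is connected.

Move each endpoint of each pair to a new pendant vertex. Replace each
vertex of degree $d>4$ by a $d\times d$ grid, and attach its edges to the
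tops of the columns. Flow entering at column $i$ and leaving at column
$j$ uses these two columns and row $i$. This preserves feasibility.
Contracting the grids takes any routing back without increasing its
congestion. The maximum degree is now four.

Next, if pair $i$ sends flow $f_i$, retain it with probability
$\min\{1,\ell^4f_i\}$ and divide its flow by this probability. By
Chernoff bounds, with high probability the new flow has congestion at
most two and value $X\geq(1-1/\ell)\LP$. Every retained pair sends
between $\ell^{-4}$ and one unit. From now on $k$ counts the retained
pairs, and only their endpoints are \emph{terminals}. Thus
\begin{equation}\label{eq:k}
 k\leq\ell^4X.
\end{equation}
Delete all components that contain no terminal.

\subsection{Compressing sets with small boundary}

Put $\theta=1/(a_0\log^2P)$ for a large constant $a_0$. A \emph{cluster}
is a connected set $C$ with $\partial(C)\leq P$ that is $\theta$-linked
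when each vertex is weighted by its number of edges leaving $C$. We
maintain a partition of $G$ into clusters in which each terminal is a
singleton. Initially all clusters are singletons.

\begin{lemma}[Splitting into clusters]\label{lem:split}
A terminal-free set $S$ with $\partial(S)\leq P$ can be partitioned in
polynomial time into clusters with at most $\partial(S)/2$ edges between
them.
\end{lemma}
\begin{proof}
Consider a current part with $b\leq P$ leaving edges. Fact~\ref{f:lr}
either certifies that it is $\theta$-linked, or splits it using
$s\leq a/(8\log_2P)$ edges, where the lighter side has $a\leq b/2$
leaving edges. The new boundaries are $a+s\leq b/\sqrt2$ and
$b-a+s\leq b$. Hence the sum of $b\log_2b$ over the parts drops by at
least $a/2-2s\log_2P\geq2s\log_2P$. It starts at no more than
$\partial(S)\log_2P$, which bounds the number of edges cut. Every
nonempty terminal-free set has a leaving edge, so the final linked parts
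are connected.
\end{proof}

We associate a \emph{model graph} $H$ with the partition, and call its
vertices \emph{nodes}. Let $z=(\log\ell)^{O(1)}$, with $z\geq4$, bound
the part size in Fact~\ref{f:chu} for $r\leq P$. By
Lemma~\ref{lem:group}, divide each cluster $C$ into connected sets, each
incident with between $z$ and $6z$ edges leaving $C$. If
$\partial(C)<z$, use $C$ as a single set. These sets are the nodes of
$H$. Its edges are the edges of $G$ between clusters, together with a
constant-degree $1$-expander on the nodes of each cluster. The maximum
degree of $H$ is $O(z)\leq\ell$.

\begin{lemma}[Model graph]\label{lem:model}
The flow transfers to simple paths of $H$ with the same value for every
pair and with node load at most $F=(\log\ell)^{O(1)}$. Conversely, walks
between terminals of $H$, at most $\gamma$ of which visit any node, yield
paths in $G$ with congestion $O(\gamma)$.
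\end{lemma}
\begin{proof}
At most $12z$ units of flow enter or leave a cluster at one node. Route
the passages through each cluster in its expander, which has at most $P$
nodes. Fact~\ref{f:lr} gives node load $O(z\log P)$. Decompose each
pair's flow into polynomially many simple paths and discard cycles.

For the converse, consider a cluster with at least two nodes. Regard its
leaving edges as pendant terminals and apply Fact~\ref{f:chu}. Each node
has at least $z$ of them and each part has at most $z$. Hall's theorem
therefore gives one representative per node, in distinct parts. Split the
expander into $O(1)$ matchings and route each between these
representatives. This realizes all its edges by paths inside the cluster
with total congestion $O(1)$. Success can be checked, so we repeat this
construction until it succeeds.

Now shorten the given walks to simple paths. Replace each expander edge
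by its realization, and cross each node inside its connected vertex set.
Every edge of $G$ is used $O(\gamma)$ times.
\end{proof}

An \emph{obstruction} is a terminal-free set $U$ of nodes with
$\partial_H(U)<\min\{|U|,P\}/\ell$.

\begin{lemma}[Progress]\label{lem:progress}
Given an obstruction, we can find a partition into clusters with fewer
edges between clusters.
\end{lemma}
\begin{proof}
Let $S$ be the union of the clusters with more than half of their nodes
in $U$, and let $U'$ be its node set. It is terminal-free. Expansion
inside the clusters gives $|U\triangle U'|\leq\partial_H(U)$. Hence
$|U'|\geq0.9|U|$ and
\[
 \partial_G(S)=\partial_H(U')\leq O(z)\,\partial_H(U)
 \leq\min\{|U|,P\}/10.
\]
Each node is incident with an edge between clusters. At least
$0.4|U|>\partial_G(S)$ such edges therefore lie inside $S$. Repartition
$S$ by Lemma~\ref{lem:split}.
\end{proof}

Whenever the construction below encounters an obstruction, we apply this
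lemma and restart with the new model graph. There are at most $|E(G)|$
restarts. We describe the final pass, which encounters none.

\subsection{Hubs}

\begin{lemma}[Hubs and access paths]\label{lem:hubs}
We can find disjoint $\ell^{-4}$-expanders in $H$, called \emph{hubs},
each containing a terminal or more than $P$ nodes. We can also give every
node an \emph{access path} of length at most $\ell^4$ to a hub, so that
each node lies on at most $\ell^8$ access paths.
\end{lemma}
\begin{proof}
Let $W$ be the set of nodes not yet in hubs. By a minimum-cut
computation, look for $S\subseteq W$ with $\partial_H(S)<|S|/(2\ell)$.
If there is one, split it recursively along approximate sparsest cuts
until all parts are $\ell^{-4}$-expanders. Each split cuts
$O(\ell^{-3})$ edges per node of its smaller side, so $O(|S|/\ell^2)$
edges are cut in total. Some part $Q$ thus has $\partial_H(Q)<|Q|/\ell$.
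Since it is not an obstruction, it contains a terminal or more than $P$
nodes. Make it a hub and continue. At termination,
\begin{equation}\label{eq:out}
 \partial_H(S)\geq|S|/(2\ell)\qquad(S\subseteq W).
\end{equation}

Hub nodes receive trivial access paths. Route the others in rounds. Let
$S$ be the unrouted set at the start of a round. Greedily add paths of
length at most $\ell^4$ from distinct nodes of $S$ to hubs, and declare
an edge saturated when $4\ell^5$ paths of this round use it. Suppose a
set $S'$ with $|S'|>|S|/2$ remains unrouted. Fewer than $|S'|/(4\ell)$
edges are then saturated. In the unsaturated graph, the balls around $S'$
of radius at most $\ell^4$ lie in $W$. By~\eqref{eq:out} and the degree
bound, each step enlarges the ball by a factor at least $1+1/(4\ell^2)$.
This is impossible in a graph of size $n^{O(1)}$. Hence $O(\ell)$ rounds
suffice, and the total node load is $O(\ell^7)\leq\ell^8$.
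\end{proof}

The \emph{class} of a hub $Q$ is the set of nodes whose access paths end
in $Q$. It has at most $\ell^8|Q|$ nodes. Call the hub and its class
\emph{small} if $|Q|<D$. A small hub contains a terminal.

Divide every other hub into connected \emph{groups} of between $D$ and
$(\ell+2)D$ nodes, using Lemma~\ref{lem:group}. For a node $v$ outside
the small classes, its \emph{tentacle} $\tau(v)$ is its access path
together with the group in which that path ends. Tentacles are connected,
and
\begin{equation}\label{eq:tentacle}
 |\tau(v)|\leq\ell^{15},\qquad
 |\{v:u\in\tau(v)\}|\leq\ell^8+\ell^8(\ell+2)D\leq\ell^{23}
 \quad\text{for every node }u.
\end{equation}

\subsection{Regions}

Contract each class, keeping parallel edges. Repeatedly split a part
along any cut with fewer than $K$ edges. The final parts are
\emph{regions}. Each is a single class or induces a $K$-edge-connected
multigraph. A small class has degree less than $\ell^9D<K$, so it is a
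region by itself. Call a node \emph{weak} if it is a terminal, lies in a
small class, or is incident with an edge between regions.

\begin{lemma}[Few weak nodes]\label{lem:weak}
There are at most $9kK$ weak nodes.
\end{lemma}
\begin{proof}
If there are $r$ regions, at most $Kr$ edges run between them. A
terminal-free region contains a hub with more than $P$ nodes. Since it is
not an obstruction, at least $P/\ell=4K$ edges leave it. At most $r/2$
regions are therefore terminal-free, and $r\leq4k$. The edges between
regions have at most $8kK$ endpoints. Terminals and small classes
contribute at most $2k+2k\ell^8D\leq kK$ further nodes.
\end{proof}

\section{Routing in arbitrary graphs}\label{sec:route}

\begin{theorem}[Rounding with repairs]\label{thm:round}
For an integer $1\leq t\leq\ell$, put
\[
 \alpha=\min\{1,\ t\eta^{1/t}/(eF)\}.
\]
A randomized polynomial-time algorithm connects at least
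$(1-2/\ell)\alpha X$ pairs in expectation by walks in $H$, at most $2t+4$
of which visit any node.
\end{theorem}

\begin{proof}
Scale the flow in $H$ by $\alpha$, and let $x_p$ be the resulting path
weights. Node loads are at most $\mu=\alpha F$, and
$(e\mu/t)^t\leq\eta$. Each pair independently chooses its path $p$ with
probability $x_p$, and no path with the remaining probability. Construct
a hierarchy for each region. We associate each node with the leaf of its
class.

\emph{Pieces.}
The weak nodes divide each flow path into \emph{runs} of other nodes.
Each run lies in one region. Divide each run of at least $3B$ nodes into
at least three \emph{segments} of between $B$ and $2B$ consecutive nodes.
The segments other than the first and last of their run are the blocks.
The end segments, shorter runs, and weak nodes are \emph{rigid} pieces.
Both ends of a path are weak, so a path with $j$ weak nodes has at most
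$5Bj$ rigid nodes.

The \emph{window} of a block consists of the block and its two
neighboring segments. Let $\sigma(b)$ be the subtree spanned by the
leaves of the nodes in this window. It has at most $6Bh$ edges. With the
nodes as ground set, (B1) and (B3) hold. If $b\in\mathcal B_S$, its window
traverses an edge of the region that leaves $S$. Each edge of a path lies
in at most three windows, and each edge of $H$ carries flow at most
$\ell$. This proves (B2). Apply the thinning procedure. A shortcut also
deletes any rigid pieces between its linked blocks; all other rigid
pieces are kept.

\emph{Discarded pairs.}
Discard a pair if a rigid node of its chosen path lies on at least $t$
other chosen paths. For a given node this has conditional probability at
most $\mu^t/t!\leq\eta$. By Lemma~\ref{lem:weak},~\eqref{eq:k}, and
$F\leq\ell$, the expected number of discarded pairs is at most
\[
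 \eta\cdot5B\cdot\alpha F\cdot9kK\leq45\ell^{-5}\alpha X
 \leq\alpha X/\ell.
\]
We connect all remaining pairs that chose a path. Each node lies in at
most $t$ of their kept blocks and at most $t$ of their rigid pieces.

\emph{Gaps.}
Consider two consecutive kept pieces $a_0,a_{r+1}$ that are not adjacent
on their path. Let $a_1,\ldots,a_r$ be the blocks between them deleted in
Step~2, where possibly $r=0$. For each $j$, the pieces $a_j,a_{j+1}$ are
either linked blocks or adjacent on the path. In the first case they lie
in the connected union~\eqref{eq:link}. In the second case one is a block
charged in Step~2, and its window contains both. It follows that $a_0$
and $a_{r+1}$ are segments in the same region, and that their leaves lie
in one connected union of charged subtrees. Thus a jump from any node of
$a_0$ to any node of $a_{r+1}$ is covered.

We use this freedom to separate the ends of the jumps. For each end,
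consider the tentacle of a uniform node in its segment. A node lies in at
most $2t$ kept segments, each serving at most two ends. It is therefore
chosen at most $4\ell/B$ times in expectation. By~\eqref{eq:tentacle},
the product of tentacle size and expected tentacle load is at most
\[
 \ell^{15}\cdot\ell^{23}\cdot4\ell/B\leq1/8.
\]
Lemma~\ref{lem:lll} chooses ends with pairwise disjoint tentacles. Merge
the jumps by Lemma~\ref{lem:merge}.

\emph{Routing between classes.}
Two edges of regions conflict if a tentacle of an endpoint of one
intersects a tentacle of an endpoint of the other.
By~\eqref{eq:tentacle}, an edge has at most
$2\ell^{15}\ell^{23}\ell\leq\chi$ conflicts. Apply
Lemma~\ref{lem:repair} in every region with more than one class. Perform
its coloring step once for all regions together, so that conflicts
between regions are avoided too. The analysis of that step is unchanged.

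Each jump now has a path through the classes of its region, possibly with
no edges. In every class it visits, we must connect the node where it
arrives to the node where it leaves. Call this pair of nodes a
\emph{passage}. Each end of a jump, and each end of an edge used, belongs
to one passage. A node of $H$ lies in at most three tentacles of passage
ends: one from the end of a jump and two from a single edge.

\emph{Routing inside hubs.}
For each passage, send one unit of flow from the uniform distribution on
the group of its first tentacle to the uniform distribution on the group
of its second. Both groups lie in the same hub. The total demand at a
node is at most $3/D$. Fact~\ref{f:lr} routes these demands inside the
hubs with node load $O(\ell^6/D)$ on paths of length $O(\ell^6)$. Since
$D=\ell^{13}$, Lemma~\ref{lem:lll} selects node-disjoint paths, one for
each passage. Extend each through its two tentacles to the ends of the
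passage.

All remaining pairs are now connected. A node is used at most $2t$ times
by kept pieces, three times by tentacles, and once by a path inside a
hub. If a high-probability step fails, return no paths. This costs at
most $1/n\leq\alpha X/\ell$ in expectation. The expected number of pairs
that choose a path is $\alpha X$, and the theorem follows.
\end{proof}

\section{Running time and choice of parameters}\label{sec:final}

The construction of Section~\ref{sec:structure} restarts polynomially
many times. All path decompositions and hierarchies have polynomial size.
The short flows of Fact~\ref{f:lr} are computed by linear programming in
a layered graph, so the distributions passed to Lemma~\ref{lem:lll} are
explicit. Each path considers each tree cut once during thinning, and
each merge removes a jump. The whole algorithm thus runs in randomized
polynomial time.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
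By Theorem~\ref{thm:round} and Lemma~\ref{lem:model}, there is an absolute
constant $c_0$ such that, for every integer $1\leq t\leq\ell$, we route
$(1-O(1/\ell))\alpha\LP$ pairs in expectation with congestion at most
$c_0t$. The number routed is at most $n$, and its expectation is at least
$\ell^{-O(1)}$. The best of polynomially many runs therefore attains a
$1-1/\ell$ fraction of this expectation with high probability.

For (i), the case $2\leq c<c_0$ is the theorem of Chuzhoy and
Li~\cite{CL}, which routes $\LP/(\log n)^{O(1)}$ pairs with congestion
two. Otherwise take $t=\lfloor c/c_0\rfloor\geq c/(2c_0)$. The upper
bound on $c$ gives $\log\ell\leq\ell^{O(1/c)}$, and hence
\[
 2/\alpha\leq2eF\,\ell^{250/t}
 =(\log\ell)^{O(1)}\ell^{250/t}\leq\ell^{O(1/c)}.
\]

For (ii), take $t=\lceil e^2F+250\ln\ell\rceil=(\log\log n)^{O(1)}$.
Then $\eta^{1/t}\geq1/e$, so $\alpha=1$. Choosing $A$ large enough for
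both cases completes the proof.
\end{proof}

\end{document}
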